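# Widths of highly excited resonances for almost every smooth potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider semiclassical Schrödinger operators in dimension $n\ge2$, either scalar or of the matrix type arising in molecular predissociation. For almost every smooth potential, we prove that all quasimodes satisfy a Harnack inequality whose exponent is the Agmon distance. It follows that every resonance created by a connected well, however excited, has width $e^{-(2S_0+o(1))/h}$, where $S_0$ is the Agmon distance from the well to the sea. Nothing is assumed about the resonant state, spectral gaps, the minimal geodesics or the ellipticity of the interaction, and analyticity is needed only near infinity. We also bound the cut-off resolvent under arbitrary trapping. The bound is subexponential when the classically allowed region is connected.

## 1. Introduction

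When a potential well is separated from infinity by a barrier, a semiclassical Schrödinger operator has resonances $\rho$ very close to the real axis. Agmon estimates give $|\operatorname{Im}\rho|=O(e^{-(2S_0-\varepsilon)/h})$, where $S_0$ is the Agmon distance across the barrier: see [HeSj] for scalar operators and [Kl] for molecular predissociation. Since the width determines the life-time of the state, the basic question is whether
$$h\ln|\operatorname{Im}\rho|\longrightarrow-2S_0 .\tag{1.1}$$

Under suitable hypotheses, this is known at the bottom of the well [HeSj, FLM, GrMa] and in dimension one (see [As]). For highly excited states in several dimensions, it was proved by Dalla Venezia and Martinez [DaMa] and by Martinez and Sordoni [MaSo], building on [Ma]. They assume analyticity, a spectral gap and, above all, that the state is not exponentially small where the minimal geodesics leave the well. The reverse Agmon estimates of Toth and Wu [ToWu] for smooth potentials rest on a hypothesis of a similar nature. Such a hypothesis concerns the unknown state. It can fail, and then (1.1) fails too [MaSo, Theorem 3.6]. Without it, the general lower bound is Burq's $e^{-C/h}$ for scalar operators [Bu], with no sharp value of $C$.

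We show here that, for almost every smooth potential, (1.1) holds for *all* the resonances of the well, along *every* sequence $h\to0$. The underlying result is that, almost surely, no solution decays from one point to another faster than the Agmon metric prescribes. In particular, no eigenfunction is exponentially small on an open part of a connected well, even if invariant tori prevent the classical flow from reaching that part.

The mechanism is the following. A random smooth potential has components of size $O(h^\infty)$, but not exponentially small, at scales below the wavelength, and they scatter in all directions. If a solution $u$ decays abnormally fast at some point, then the scattered wave must nearly vanish in $ch^{1-n}$ independent channels, and each channel costs a factor $e^{-\delta/h}$ in probability. On the other hand, periodic trajectories have measure zero, so that $u$ is determined, to exponential accuracy, by $o(h^{1-n})$ parameters. A union bound over these parameters leaves a probability $O(\exp(-c'h^{-n}))$. The argument is local, so turning points and the crest (where two potentials cross) need no separate treatment.

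Balancing a net against small-ball probabilities is a standard idea for random matrices; see in particular Rudelson and Vershynin [RuVe]. Random potentials were used by Sjöstrand [Sj] to count resonances. Other borrowed ideas are credited where they appear.

Sections 2 and 3 contain the assumptions and the results. Section 4 recalls Carleman estimates and bounds the number of quasimodes. Section 5 gives a lower bound on products of solutions, and Section 6 constructs the channels. The probabilistic estimate is proved in Section 7 and the Harnack inequality in Section 8. Section 9 deals with resonances, and Section 10 with examples.

## 2. Assumptions

Let $n\ge2$ and $N\ge1$. On $L^2(\mathbb R^n;\mathbb C^N)$ we consider operators of the form
$$P=-h^2\Delta+\operatorname{diag}(V_1,\dots,V_N)+h\mathbf W ,\tag{2.1}$$
where the $V_j$ are real and $\mathbf W$ is formally selfadjoint, with zero diagonal and with entries of the form $r_0(x)+hr_1(x)\cdot\nabla$ above the diagonal. All coefficients are smooth and bounded together with their derivatives. The case $N=1$ is the scalar one, and $N=2$ is the case of [MaSo]. We set $p_j=\xi^2+V_j(x)$.

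We first define "almost every". Fix any operator $P^0$ of the form (2.1), a connected open set $\Omega\subset\mathbb R^n$, and $\eta\in(0,1]$. Fix $0\le\vartheta\in C_0^\infty(\mathbb R^n)$ such that
$$\sum_{\gamma\in\mathbb Z^n}\vartheta(x-\gamma)=1,\qquad \sum_{\gamma\in\mathbb Z^n}\gamma\,\vartheta(x-\gamma)=x ,$$
for instance the convolution of $\prod_i(1-|x_i|)_+$ with an even mollifier. Put $\vartheta_{k,\gamma}(x)=\vartheta(2^kx-\gamma)$. By Taylor's formula, $\sum_\gamma f(2^{-k}\gamma)\vartheta_{k,\gamma}\to f$ in $C^1$ for $f\in C_0^\infty$.

Consider the indices $\alpha=(k,\gamma,j,j')$ with $k\ge1$, $\operatorname{supp}\vartheta_{k,\gamma}\subset\Omega$ and $j\le j'$. We call $k$ the *level* of $\alpha$. Denoting the elementary matrices by $\mathbf E_{jj'}$, set
$$e_\alpha=\vartheta_{k,\gamma}\mathbf E_{jj}\quad(j=j'),\qquad e_\alpha=h\vartheta_{k,\gamma}(\mathbf E_{jj'}+\mathbf E_{j'j})\quad(j<j').$$
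From now on,
$$P=P^0+\sum_\alpha t_\alpha e_\alpha ,\tag{2.2}$$
where the $t_\alpha$ are independent and uniformly distributed in $[-\eta2^{-k^2},\eta2^{-k^2}]$.

Thus $P$ is again of the form (2.1), and $V_j$ will denote its potentials. It is obtained by adding to the potentials and to the coefficients $r_0$ of $P^0$ real functions that do not depend on $h$ and are $O(\eta)$ in every $C^m$ norm. Since $P^0$ is arbitrary and the law of the perturbation does not depend on it, this is "almost every" in the sense of prevalence [HSY].

For $E\in\mathbb R$, set
$$\kappa(x)=\big(\min_jV_j(x)-E\big)_+^{1/2},\qquad \mathcal A_E=\{\kappa=0\}.$$
Let $d_E$ be the Agmon distance associated with $\kappa^2dx^2$, and $d_E^\Omega$ the one obtained by using only paths in $\Omega$. We consider energies $E$ satisfying the following.

**Assumption 1.** *The sets $\{V_j\le E\}$ are pairwise disjoint, and $\nabla V_j\ne0$ on $\{V_j=E\}$.*

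**Assumption 2.** *Every periodic trajectory of energy $E$ of each $p_j$ passes over $\Omega$.*

For $N=1$ and $\Omega=\mathbb R^n$, these only say that $E$ is a regular value of the potential. For the results on resonances, we fix a compact interval $I$ and add:

**Assumption 3.** *The coefficients of $P^0$ extend to bounded holomorphic functions on a set $\{|\operatorname{Re}x|>C,\ |\operatorname{Im}x|<|\operatorname{Re}x|/C\}$. On this set $\inf\operatorname{Re}V^0_j>\max I$ for $j<N$, and $V_N^0$ has a limit smaller than $\min I$ at infinity. Moreover $\Omega=B(0,R)$, with $R$ so large that, for $|x|\ge R$ and $E\in I$,*
$$V_j>E\ \ (j<N),\qquad V_N<E,\qquad 2(E-V_N)-x\cdot\nabla V_N>0 .\tag{2.3}$$

By the Cauchy inequalities, every large $R$ satisfies (2.3). The last inequality makes $|x|^2$ strictly convex along trajectories outside $\Omega$, so Assumption 3 implies Assumption 2 for $E\in I$. The *sea* $\mathcal M_E$ is the unbounded component of $\mathcal A_E$, and we set
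$$S(E)=\max_{x\in\mathcal A_E}d_E(x,\mathcal M_E).$$

We write $\|\cdot\|_Y$ for the norm of $L^2(Y)$, and $H^s_h$ for the semiclassical Sobolev spaces. If $B$ is a ball, $sB$ is the concentric ball $s$ times as large. The parameter $z$ is always real, and "for $(h,z)$ close to $(0,E)$" means for $0<h<h_0$ and $|z-E|<h_0$, with some $h_0>0$.

## 3. Main Results

**Theorem 3.1.** *Almost surely, the following holds for every $E$ satisfying Assumptions 1 and 2. Let $X$ be an open ball, $K\subset\Omega$ compact, $Y\subset\Omega$ open and non-empty, and $\varepsilon>0$. Put $D=\max_{x\in K}d_E^\Omega(x,Y)$. Then, for $(h,z)$ close to $(0,E)$ and all $u\in H^2_0(X)$,*
$$\|u\|_K\le e^{(D+\varepsilon)/h}\big(\|u\|_Y+\|(P-z)u\|\big).\tag{3.1}$$

A first consequence is that the Agmon estimates are sharp for all excited bound states.

**Corollary 3.2.** *Let $\Omega=\mathbb R^n$. Almost surely, the following holds. Suppose that $E$ satisfies Assumption 1, that $\liminf_{|x|\to\infty}V_j>E$ for all $j$, and that $\mathcal A_E$ is connected. Then, for any sequence of normalized eigenfunctions $u_h$ with $h\to0$ and eigenvalues tending to $E$, and any non-empty bounded open set $Y$,*
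$$h\ln\|u_h\|_Y\longrightarrow-d_E(\mathcal A_E,Y).$$

Under Assumption 3, resonances and the continuation of the cut-off resolvent from the upper half-plane are defined by complex distortion (see Section 9.2).

**Theorem 3.3.** *Under Assumption 3, the following holds almost surely, for every $E\in I$ satisfying Assumption 1, every $\varepsilon>0$ and every $\chi\in C_0^\infty(\mathbb R^n)$. If $(h,\operatorname{Re}\rho)$ is close to $(0,E)$ and $|\operatorname{Im}\rho|\le e^{-(2S(E)+\varepsilon)/h}$, then $\rho$ is not a resonance and*
$$\|\chi(P-\rho)^{-1}\chi\|\le e^{(2S(E)+\varepsilon)/h}.$$

There is no hypothesis on the trapped set here, and $S(E)=0$ when $\mathcal A_E$ is connected. For a well in an island, the exponent is attained by every resonance.

**Theorem 3.4.** *Under Assumption 3, the following holds almost surely, for every $E\in I$ satisfying Assumption 1. Suppose that $\mathcal A_E$ has exactly one bounded component $U$, and that every trajectory of $p_N$ of energy $E$ over $\mathcal M_E$ goes to infinity as $t\to\pm\infty$. Put $S_0=d_E(U,\mathcal M_E)$. Then, for any sequence $h\to0$ and any resonances $\rho(h)\to E$ with $|\operatorname{Im}\rho(h)|\le h$,*
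$$h\ln|\operatorname{Im}\rho(h)|\longrightarrow-2S_0 .$$

**Remark 3.5.** This is the conclusion of [MaSo, Theorem 3.4], without Assumptions 3 to 6 of that paper and with analyticity only near infinity. The words "almost surely" cannot be removed: see Section 10.

## 4. Preliminaries

### 4.1. Carleman estimates

Let $X$ be a bounded open set and $\psi$ a smooth real function with $\nabla\psi\neq0$ on $\overline X$. Suppose that, over $\overline X$ and for every $j$,
$$\xi\perp\nabla\psi,\quad \xi^2=|\nabla\psi|^2+E-V_j\quad\Longrightarrow\quad 2\psi''(\xi,\xi)+2\psi''(\nabla\psi,\nabla\psi)-\nabla V_j\cdot\nabla\psi>0.\tag{4.1}$$
Then, for $(h,z)$ close to $(0,E)$,
$$h^{1/2}\|e^{\psi/h}w\|_{H^1_h}\le C\|e^{\psi/h}(P-z)w\|,\qquad w\in H^2_0(X).\tag{4.2}$$
For $N=1$ this is the classical Carleman estimate [Zw, Section 7.2]. For a system one adds the scalar estimates and absorbs $h\mathbf W$. The constants are uniform under small $C^\infty$ changes of the $V_j$, and for $\mathbf W$ in a bounded set. The choice $\psi=Ce^{x_1}$ with $C$ large gives
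$$\|w\|\le e^{C_X/h}\|(P-z)w\|,\qquad w\in H^2_0(X).\tag{4.3}$$

We also need a rescaled version. Let $x=x_0+\varrho y$ with $\varrho\le1$, and put $\lambda=\varrho/h$. For $\tau\ge1+\lambda$, the operator $\tau^{-2}\lambda^2(P-z)$ has the form (2.1) in the variable $y$. Its semiclassical parameter is $1/\tau$, its potentials are $O(\lambda^2/\tau^2)$ in $C^\infty$, and its interaction has bounded coefficients. Hence, if $\psi(y)$ satisfies (4.1) with $V_j\equiv E$ on the closure of a bounded open set, then for $w$ supported in that set,
$$\|e^{\tau\psi}w\|\le C\|e^{\tau\psi}\lambda^2(P-z)w\|,\qquad\tau\ge C(1+\lambda).\tag{4.4}$$
This is uniform in $x_0$, $\varrho$, the $t_\alpha$ and bounded $z$. With $\psi=e^{y_1}$, duality gives:
$$\text{if $B$ has radius $\varrho$, then $P-z$ has a right inverse on $L^2(9B)$ of norm at most $e^{C(1+\varrho/h)}$.}\tag{4.5}$$

### 4.2. Periodic trajectories

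The next lemma is a transversality argument of Kupka–Smale type.

**Lemma 4.1.** *Almost surely, for every $E$ satisfying Assumptions 1 and 2 and every $j$, the periodic points form a set of Liouville measure zero in $p_j^{-1}(E)$.*

*Proof.* We drop $j$ and denote the Hamilton flow by $\phi_s$. The trajectories on which $\xi$ vanishes somewhere issue from the $(n-1)$-dimensional manifold $\{V=E\}\times\{0\}$. They fill a null set, since $n<2n-1$, and we disregard them.

Fix $(x,\omega)\in\Omega\times S^{n-1}$. For $E>V(x)$ put
$$m_0=(x,\sqrt{E-V(x)}\,\omega),\qquad F(t,E,T)=\phi_T(m_0)-m_0,\qquad t=(t_\alpha).$$
Suppose that $m_0$ has minimal period $T$, and let $x(s)$ be the base curve. At a self-intersection the two velocities have equal length. They are not equal, by minimality of $T$. They are not opposite, since $\xi$ would then vanish halfway, by reversibility. So the self-intersections are transversal, hence finite in number, and some small ball $B\Subset\Omega\setminus\{x\}$ meets the curve in one arc, travelled once.

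The derivative of $F$ with respect to $V$ in a direction $f\in C_0^\infty(B)$ is
$$\int_0^Td\phi_{T-s}\big(0,-\nabla f(x(s))\big)\,ds .$$
Let $Z$ be symplectically orthogonal to all these vectors, and let $y(s)$ be the position component of $d\phi_{s-T}Z$. Then $\int y(s)\cdot\nabla f(x(s))\,ds=0$ for all $f$. Taking $f$ vanishing on the arc gives $y=c(s)\dot x$ there, and a general $f$ shows that $c$ is constant. The momentum component is $\dot y/2$, so $Z=cH_p$.

The derivative therefore has rank at least $2n-1\ge3$. By $C^1$ approximation, three components of $F$ have a non-zero Jacobian with respect to three of the $t_\alpha$, and this persists in a neighborhood of $(t,E,T)$. When the other $t_\alpha$ are fixed, the zeros of $F$ in this neighborhood lie on a two-dimensional manifold, whose projection onto the three chosen variables is null.

Countably many such neighborhoods suffice. Hence the probability that $m_0$ is periodic for some $E$ is zero. By Fubini's theorem, almost surely, the set of $(x,\omega)$ which are periodic for some $E$ is null. So, for each $E$, the periodic points over $\Omega$ form a null set. By Assumption 2, every other periodic point is the image of one of these by some $\phi_s$ with $s\in\mathbb Q$. ∎

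### 4.3. The number of quasimodes

Let $X$ be a ball. The form $\|(P-z)u\|^2$ on $H^2_0(X)$ defines a selfadjoint operator on $L^2(X)$ with compact resolvent. Let $\Pi$ be its spectral projector for $[0,h^4]$, and $m=\operatorname{rank}\Pi$. Then
$$\|u\|\le\|\Pi u\|+h^{-2}\|(P-z)u\|,\qquad u\in H^2_0(X).\tag{4.6}$$

**Lemma 4.2.** *If $E$ satisfies Assumption 1 and the conclusion of Lemma 4.1, then $m=o(h^{1-n})$ as $(h,z)\to(0,E)$.*

*Proof.* We follow Duistermaat and Guillemin [DuGu]. Put $P_j=-h^2\Delta+V_j$, and let $u\in\operatorname{Ran}\Pi$ be normalized, so that $\|(P-z)u\|\le h^2$. By ellipticity, $u_j=O(h)$ in $H^2_h$ away from $\{V_j\le E\}$.

Choose $\chi_j\in C_0^\infty$ equal to 1 near $\{V_j\le E\}\cap\overline X$ and supported where the other potentials exceed $E$. Then $\chi_ju_j=u_j+O(h)$ and $(P_j-z)\chi_ju_j=O(h^2)$. Choose $a_j\in C_0^\infty(\mathbb R^{2n};[0,1])$ equal to 1 near the part of $p_j^{-1}(E)$ over $\overline X$. Let $\theta\in\mathcal S(\mathbb R)$ be real, with $\theta(0)=1$ and $\operatorname{supp}\hat\theta\subset[-1,1]$. For fixed $T$, the operators
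$$G_j=\operatorname{Op}_h(a_j)\,\theta\big(T(P_j-z)/h\big)$$
satisfy $G_ju_j=u_j+O(h)$. Hence $m\le2\sum_j\|G_j\|_{HS}^2$.

We use the standard local trace formula (see [DiSj, Chapters 10–11]). Let $A=\operatorname{Op}_h(a)$ with $a\in C_0^\infty$, and let $\hat g\in C_0^\infty(\mathbb R)$. If no point of $\operatorname{supp}a\cap p_j^{-1}(E)$ has a non-zero period in $\operatorname{supp}\hat g$, then, uniformly for $z$ near $E$,
$$\operatorname{tr}\Big(A^*A\,g\Big(\frac{P_j-z}h\Big)\Big)=\frac{h^{1-n}}{(2\pi)^n}\Big(\int g\cdot\int_{p_j=z}|a|^2\,dL+O(h)\Big),$$
where $dL$ is the Liouville measure.

The points of $\operatorname{supp}a_j\cap p_j^{-1}(E)$ with a period in $(0,2T]$ form a compact null set. Write $a_j=a'+a''$ with $a',a''\ge0$, where $a'$ vanishes near this set and $\int_{p_j=E}|a''|^2dL\le\epsilon$.

By the formula, $a'$ contributes at most $(C/T+o(1))h^{1-n}$ to $\|G_j\|_{HS}^2$. For $a''$, apply the formula with $g\ge1_{[-1,1]}$ and $\hat g$ supported near 0, at the energies in $z+h\mathbb Z$, and sum using the decay of $\theta$. The contribution is at most $(C_T\epsilon+o(1))h^{1-n}$. Let $\epsilon\to0$, then $T\to\infty$. ∎

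## 5. Products of solutions

Here $z$ lies in a fixed bounded interval, and all the estimates are uniform in the $t_\alpha$. We show that the perturbation couples any two solutions of moderate growth.

**Proposition 5.1.** *There are $C_1\ge1$ and $k_0\in\mathbb N$ with the following property. Let $B$ be a ball of radius $r$ with $9B\subset\Omega$, let $r\le\delta\le1$, and let $h\in[2^{-\ell-1},2^{-\ell}]$ with $\ell$ large enough, depending on $r$ and $\delta$. Suppose that*
$$\|u\|_B=\|v\|_B=1,\qquad\|u\|_{9B},\ \|v\|_{9B}\le e^{\delta/h},$$
$$\|(P-z)u\|_{9B}\le e^{-C_1\delta/h},\qquad (P-z)v=0\ \text{ in }9B .$$
*Then $|\langle e_\alpha u,v\rangle|\ge e^{-C_1\delta/h}$ for some $\alpha$ of level $k_0\ell$ with $\operatorname{supp}e_\alpha\subset9B$.*

The usual bound on the vanishing order would lose a factor $\ln(1/h)$ in the exponent. We avoid this by descending through balls of decreasing doubling index, an idea taken from Logunov and Malinnikova [Lo, LoMa]. Put
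$$D_u(B)=\ln\big(\sup\nolimits_{8B}|u|\,/\sup\nolimits_B|u|\big).$$

**Lemma 5.2.** *There is an absolute constant $C_0$ with the following property. Let $B$ have radius $\varrho\le1$, let $u$ be a bounded solution of $(P-z)u=0$ in $8B$, not identically zero on $B$, and let $A$ be a positive multiple of 8. Put $\Gamma=C_0A^{1/4}D_u(B)+C_A(1+\varrho/h)$, with $C_A$ large enough. Then every ball $B'$ of radius $\varrho/A$ centered in $\overline B$ satisfies*
$$\sup\nolimits_{B'}|u|\ge e^{-\Gamma}\sup\nolimits_{8B}|u|,\quad\text{and hence}\quad D_u(B')\le\Gamma.\tag{5.1}$$
*Moreover, one of these balls satisfies $D_u(B')\le8\Gamma/A$.*

*Proof.* Normalize $\sup_{8B}|u|=1$, and rescale by $\varrho$ around the center of $B'$. The weight $\psi=|y|^{-1/4}$ satisfies (4.1) with $V_j\equiv E$, because as a function of the radius it has $\psi''+\psi'/|y|>0$.

Apply (4.4) to $u$ times a cut-off supported in $\{1/(4A)<|y|<5\}$ and equal to 1 on $\{1/(2A)\le|y|\le4\}$. Together with interior elliptic estimates, this gives, for $\tau\ge C_A(1+\varrho/h)$,
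$$e^{-D_u(B)}\le C_A\tau^C\big(e^{\tau(4A)^{1/4}}\sup\nolimits_{B'}|u|+e^{-c\tau}\big),\qquad c=3^{-1/4}-4^{-1/4}.$$
The choice $\tau=2D_u(B)/c+C_A'(1+\varrho/h)$ absorbs the last term and proves (5.1).

Let $x_0$ be the center of $B$, put $B^i=B(x_i,\varrho/A)$, and let $x_{i+1}$ be a maximum point of $|u|$ on $\overline{8B^i}$. Then $x_i\in\overline B$ for $i\le A/8$, and $\sup_{B^{i+1}}|u|\ge e^{D_u(B^i)}\sup_{B^i}|u|$. By (5.1), $\sum_{i<A/8}D_u(B^i)\le\Gamma$. ∎

*Proof of Proposition 5.1.* Suppose first that $u$ is an exact solution. By elliptic estimates, $D_u(B)$ and $D_v(B)$ are at most $2\delta/h$.

Use the last assertion of Lemma 5.2 for $u$, and then, starting from the ball obtained, for $v$. At each of these two steps, control the other function by (5.1). Both doubling indices are then multiplied by at most $8C_0^2A^{-1/2}$, up to an additive term $C(1+\varrho/h)$. Fix $A$, a power of 2, such that this factor is at most $1/2$.

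By iteration we obtain balls $B_i$ of radii $\varrho_i=rA^{-2i}$, with $B_0=B$ and $8B_{i+1}\subset8B_i$. The numbers $D_i=D_u(B_i)+D_v(B_i)$ satisfy
$$D_{i+1}\le\tfrac12D_i+C(1+\varrho_i/h),\qquad\text{so that}\qquad D_i\le C(1+2^{-i}\delta/h).$$
By (5.1), the suprema of $|u|$ and $|v|$ decrease from $B_i$ to $B_{i+1}$ by at most a factor $\exp(C(1+2^{-i}\delta/h))$. Therefore
$$D_\ell\le C,\qquad\varrho_\ell\le h,\qquad G:=\sup\nolimits_{B_\ell}|u|\cdot\sup\nolimits_{B_\ell}|v|\ge e^{-C\delta/h}.$$

On $4B_\ell$ we now have $|\nabla u|\le C\varrho_\ell^{-1}\sup_{B_\ell}|u|$, and likewise for $v$. So $|u|\ge\frac12\sup_{B_\ell}|u|$ on a ball of radius $\varrho_\ell/A'$ centered in $\overline{B_\ell}$, with $A'$ a constant. By (5.1) for $v$, this ball contains a point $x_*$ where $|u||v|\ge cG$.

The functions $s_{jj'}=u_j\bar v_{j'}+u_{j'}\bar v_j$ satisfy
$$\sum_{j,j'}|s_{jj'}|^2=2|u|^2|v|^2+2\Big|\sum_ju_jv_j\Big|^2 .$$
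Hence one of them has $|s_{jj'}(x_*)|\ge c'G$, and it varies by at most half this amount on $B(x_*,c''\varrho_\ell)$.

Take $2^{k_0}=2A^2$ and $k=k_0\ell$. For large $\ell$, some $\vartheta_{k,\gamma}$ is supported in this last ball. The corresponding $\alpha$ satisfies $|\langle e_\alpha u,v\rangle|\ge ch2^{-nk}G\ge e^{-C'\delta/h}$.

In general, (4.5) shows that $u$ differs from an exact solution by $O(e^{(C-C_1)\delta/h})$ in $L^2(9B)$. Apply the above to that solution, with $2\delta$ in place of $\delta$, and take $C_1$ large. ∎

## 6. Construction of test solutions

In this section the $t_\alpha$ are fixed, $X$ is a ball, and $E$ satisfies Assumption 1 and the conclusion of Lemma 4.2.

**Proposition 6.1.** *Let $x_0\in X$, let $\zeta\in\mathbb R^n$ satisfy $|\zeta|>\kappa(x_0)$, and put $l(x)=\zeta\cdot(x-x_0)$. There are $b_0,C>0$ with the following property. For every small $s>0$ and every open ball $B\ni x_0$ whose radius $r$ is small enough (depending on $s$), there is $c>0$ such that, for $(h,z)$ close to $(0,E)$, there is a space $\mathcal V\subset L^2(X)$ of dimension at least $ch^{1-n}$ on which the following holds. For $v\in\mathcal V$, the distribution $f=(P-z)v$ on $X$ belongs to $L^2$, it vanishes in $9B$ and outside $B(x_0,2s)$, and*
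$$\|v\|_{9B}\le e^{Cr/h}\|v\|_B,\qquad\|v\|_X\le e^{Cs/h}\|v\|_B,\qquad\|e^{-l_+/h}f\|\le e^{-b_0s/h}\|v\|_B .$$

We take $x_0=0$ and $\zeta=(0,\dots,0,|\zeta|)$, we write $x=(x',x_n)$, and we number the components so that $V_1(0)=\min_jV_j(0)$.

### 6.1. In the barrier and at turning points

Assume $V_1(0)\ge E$. On $\{|y|\le2\}$ put
$$\psi_0(y)=\kappa(0)y_n+\epsilon\big(e^{5g(y)}-1\big),\qquad g(y)=y_n-|y'|^2 .$$
On the annulus $\{1\le|y|\le2\}$ we have $g<0$ where $y_n\le1/4$. So, for a small fixed $\epsilon>0$ and some $b_0>0$,
$$\psi_0\le l_+-2b_0\quad\text{on }\{1\le|y|\le2\}.\tag{6.1}$$

Since $\partial_ng=1\le|\nabla g|$, we have $\nabla g\cdot\nabla\psi_0\ge|\nabla\psi_0|>0$. Since also $g''\ge-2$, it follows that, for $|\xi|\le|\nabla\psi_0|$,
$$\psi_0''(\xi,\xi)+\psi_0''(\nabla\psi_0,\nabla\psi_0)\ge(25-20)\,\epsilon e^{5g}|\nabla\psi_0|^2>0 .$$
Put $\psi(x)=s\psi_0(x/s)$. Its Hessian is $s^{-1}\psi_0''$, and $E-V_j\le Cs$ on $B(0,2s)$. Hence $\psi$ satisfies (4.1) on that ball for small $s$. By (4.2) and duality, $Q=e^{-\psi/h}(P-z)e^{\psi/h}$ has a right inverse of norm $O(h^{-1/2})$ on $L^2(B(0,2s))$.

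The first diagonal entry of the principal symbol of $Q$ is $q=(\xi-i\nabla\psi)^2+V_1-z$. It has real zeros over $x=0$, because $|\nabla\psi(0)|>\kappa(0)$ and $n\ge2$. By (4.1), $\{\operatorname{Re}q,\operatorname{Im}q\}<0$ on $q^{-1}(0)$, which is thus a manifold of dimension $2n-2$.

We use Hörmander's Gaussian solutions. By [Hö, Section 6.1], this sign of the bracket provides, at each $\beta=(x_\beta,\xi_\beta)\in q^{-1}(0)$, a symmetric matrix $M_\beta$ with $\operatorname{Im}M_\beta>0$ and $\partial_xq+M_\beta\partial_\xi q=0$. Locally, $M_\beta$ and $(\operatorname{Im}M_\beta)^{-1}$ can be taken bounded. Let
$$G_\beta=h^{-n/4}\exp\frac ih\Big(\xi_\beta\cdot(x-x_\beta)+\tfrac12M_\beta(x-x_\beta)\cdot(x-x_\beta)\Big)\,(1,0,\dots,0).$$
Extend the coefficients of $Q$ to $\mathbb R^n$, with bounded derivatives. By Taylor's formula, both $G_\beta$ and $h^{-1}QG_\beta$ have the form $h^{-n/4}e^{i\xi_\beta\cdot x/h}S((x-x_\beta)/\sqrt h)$, with $S$ in a bounded subset of the Schwartz space. The inner product of two such functions is $O(\langle(\beta-\beta')/\sqrt h\rangle^{-\infty})$.

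Choose $ch^{1-n}$ points $\beta$ at mutual distances at least $T\sqrt h$, with $x_\beta$ in a fixed compact subset of $B$. If $T$ is a large constant, Schur's test shows that the $G_\beta$ are linearly independent and that $\|QG\|\le Ch\|G\|$ on their span. The mass of such a $G$ outside $B$ is exponentially small.

Correct $G$ by means of the right inverse of $Q$; the correction is $O(h^{1/2})\|G\|$. We obtain a space of the same dimension, consisting of exact solutions of $Q\tilde v=0$ in $B(0,2s)$ with $\|\tilde v\|_{B(0,2s)}\le2\|\tilde v\|_B$.

Let $\chi\in C_0^\infty(B(0,2s))$ equal 1 on $B(0,s)$, and put $v=\chi e^{\psi/h}\tilde v$. Then $f$ is supported in $\{s\le|x|<2s\}$, and $\|e^{-\psi/h}f\|=O(\|\tilde v\|_B)$ by interior estimates. Since $|\psi(x)|\le C|x|$ with $C$ independent of $s$, the proposition follows from (6.1) when $r/s$ is small.

### 6.2. Inside the allowed region

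Assume $V_1(0)<E$. By Assumption 1, the other potentials exceed $E$ near 0. Fix $r'>0$ with $B(0,r')\subset B$, and a non-zero $\chi\in C_0^\infty(\{|x'|<r'/2\})$.

For small $\xi'\in\mathbb R^{n-1}$, solve $|\nabla\varphi|^2+V_1=z$ near 0, with $\varphi|_{x_n=0}=x'\cdot\xi'$ and $\partial_n\varphi>0$. The WKB construction gives functions $w_{\xi'}=e^{i\varphi/h}a(x,\xi';h)$ such that
$$(P-z)w_{\xi'}=O(h^\infty)\ \text{ on }\{|x_n|\le s\},\qquad a|_{x_n=0}=(\chi,0,\dots,0)+O(h).$$
Here the first component of $a$ solves transport equations, and the others are determined algebraically. For small $s$ and $\xi'$, the support of $a$ lies in $\{|x'|\le(r'+|x_n|)/2\}$.

Let $\xi'$ range over the $ch^{1-n}$ points of $Th\mathbb Z^{n-1}$ in a small fixed ball, and put $w=\sum c_{\xi'}w_{\xi'}$ with $\sum|c_{\xi'}|^2=1$. On each hyperplane $x_n=\text{const}$, non-stationary phase shows that the cross terms are $O(\langle(\xi'_1-\xi'_2)/h\rangle^{-\infty})$. For $T$ a large constant, Schur's test gives
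$$\|w(\cdot,x_n)\|_{L^2_{x'}}+\|hD_nw(\cdot,x_n)\|_{L^2_{x'}}\le C,\qquad\operatorname{Re}\langle hD_nw,w\rangle_{L^2_{x'}}\ge1/C .$$

Let $\chi_0(x_n)$ and $\chi_1(x_n)$ increase from 0 to 1 within $(-r'/4,r'/4)$ and $(s/2,s)$ respectively. Put $g=[P,\chi_0]w$ and $g_1=[P,\chi_1]w$. Both are $O(h)$, and they are supported respectively in $B$ and in $Y=\{|x|<2s,\ x_n>s/2\}$.

The function $\tilde w=(\chi_0-\chi_1)w$ satisfies $(P-z)\tilde w=g-g_1+O(h^\infty)$. Since $[P,\chi_0]=-2ih\chi_0'hD_n+O(h^2)$, we have
$$|\operatorname{Im}\langle g,\tilde w\rangle|\ge h/C .$$
In particular, the functions $g$ span a space $\mathcal G\subset L^2(B)$ of dimension at least $ch^{1-n}$. We claim that
$$h^3\|g\|\le\|(P-z)u-g\|+\|u\|_Y+\|\Pi u\|,\qquad u\in H^2_0(X),\ g\in\mathcal G.\tag{6.2}$$

By homogeneity we may take $g$ as above. Suppose that the right-hand side is at most $h^3$. Then $\|u\|=O(h^{-1})$ by (4.6). Therefore
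$$\langle g,\tilde w\rangle=\langle u,g-g_1\rangle+O(h^3)=\langle u,(P-z)u\rangle+O(h^2).$$
The last inner product is real, which contradicts the lower bound on the imaginary part. This proves (6.2).

By (6.2), the map $((P-z)u-g,\,u|_Y,\,\Pi u)\mapsto-g$ is well defined. It extends to an operator $J:L^2(X)\oplus L^2(Y)\oplus\operatorname{Ran}\Pi\to\mathcal G$ of norm $O(h^{-3})$. For $g'\in\mathcal G$ write $J^*g'=(v,-f,\pi)$. Then
$$\langle(P-z)u-g,v\rangle-\langle u,f\rangle+\langle\Pi u,\pi\rangle=-\langle g,g'\rangle\qquad\text{for all }u,g .$$
Taking $u=0$ and $g=g'$ gives $\|v\|_B\ge\|g'\|$.

By Lemma 4.2, the condition $\pi=0$ defines a subspace of $\mathcal G$ of codimension $o(h^{1-n})$. Let $\mathcal V$ be the corresponding space of functions $v$. Taking $g=0$ gives $(P-z)v=f$ in $X$, with $f\in L^2(Y)$, and we have $\|v\|_X+\|f\|\le Ch^{-3}\|v\|_B$. The proposition follows, with $b_0=|\zeta|/4$. ∎

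## 7. Probability of an abnormal decay

Fix the following data: a bounded interval for $z$; a ball $X$; a ball $B$ of radius $r$ with $9B\subset X\cap\Omega$; a bounded measurable real function $\phi$ on $X$; and positive numbers $\delta,a,L,c$ such that
$$r\le\delta\le1,\qquad b:=2(C_1+5)\delta\le a.\tag{7.1}$$
Put $C_2=2(L+2a)+1$ and $\mu=c\delta/(2C_2)$. We call $(t,h,z)$ *bad* if the following three conditions hold.

1. The rank of $\Pi$ is at most $\mu h^{1-n}$.

2. There is $u\in H^2_0(X)$ with $\|u\|_B=1$ and
$$\|u\|_{9B}\le e^{\delta/h},\quad\|u\|\le e^{L/h},\quad\|e^{\phi/h}u\|\le1,\quad\|(P-z)u\|\le e^{-2a/h}.$$

3. There is a space $\mathcal V\subset L^2(X)$ of dimension $\nu=\lceil ch^{1-n}\rceil$ such that, for $v\in\mathcal V$, $f=(P-z)v$ belongs to $L^2(X)$ and vanishes in $9B$, and
$$\|v\|_{9B}\le e^{\delta/h}\|v\|_B,\quad\|v\|\le e^{a/h}\|v\|_B,\quad\|e^{-\phi_+/h}f\|\le e^{-b/h}\|v\|_B .$$

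**Proposition 7.1.** *For almost every $t$, there is no bad triple $(t,h,z)$ with $h$ small enough.*

*Proof.* Consider the event that $(t,h,z)$ is bad for some $z$ and some $h\in[2^{-\ell-1},2^{-\ell}]$. It is the projection of a Borel subset of a Polish space, so it is measurable for the completed probability. By the Borel–Cantelli lemma, it suffices to bound its probability by $\exp(-c'2^{n\ell})$ for large $\ell$.

*Step 1: discretization.* Divide the range of $(h,z)$ into $e^{O(1/h)}$ cells of diameter at most $e^{-(L+2a+1)/h}$, and fix one cell. Exponentials of the form $e^{C/h}$ are constant on it, up to a factor $1+o(1)$.

Let $\mathcal J$ be the set of $\alpha$ of level $k_0\ell$ with $\operatorname{supp}e_\alpha\subset9B$, and condition on all the other $t_\alpha$. The vector $(t_\alpha)_{\alpha\in\mathcal J}$ is uniformly distributed in a cube of side $2\eta2^{-k_0^2\ell^2}=e^{-o(1/h)}$. Divide it into equal cubes of side $\sigma$, with
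$$\tfrac12e^{-b/(2h)}\le\sigma\le e^{-b/(2h)} ,$$
and condition on one of these cubes.

Suppose that the chosen cube and cell contain a bad triple, and let $\Pi$ be the projector of one such triple. On the cube and the cell, $P-z$ varies by $O(\sigma)$ as an operator from $H^2_h$ to $L^2$. By (4.6) and ellipticity, we have throughout
$$\|w\|\le C\|\Pi w\|+Ch^{-2}\|(P-z)w\|,\qquad w\in H^2_0(X).\tag{7.2}$$

Divide the ball of radius $2e^{L/h}$ in $\operatorname{Ran}\Pi$ into at most $\exp(C_2\mu h^{-n})$ sets of diameter at most $e^{-2a/h}$. For each of these sets, the bad triples admitting a function $u$ with $\Pi u$ in the set will be called a *class*.

*Step 2: linear constraints within a class.* Fix a member $(t,h,z)$ of a class, with its operator $P$, its function $u$ and its space $\mathcal V$. Let $(t',h',z')$, with its function $u'$, be any other member. Put
$$p=\sum_{\alpha\in\mathcal J}(t'_\alpha-t_\alpha)e_\alpha,\qquad w=u'-u .$$
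The matrix $p$ is $O(\sigma)$ and is supported in $9B$. By the choice of the cells,
$$(P-z)w=-pu'+O(e^{-2a/h})\quad\text{in }L^2.\tag{7.3}$$
So (7.2) gives $\|w\|\le\sigma e^{2\delta/h}\le1$. Together with condition 2, this yields $\|e^{\phi_+/h}w\|\le4$.

Take the inner product of (7.3) with $v\in\mathcal V$, $\|v\|_B=1$:
$$|\langle pu',v\rangle|\le|\langle w,f\rangle|+Ce^{-a/h}\le Ce^{-b/h}\le C\sigma^2 .$$
Since $|\langle pw,v\rangle|\le C\sigma^2e^{3\delta/h}$, we obtain
$$|\langle pu,v\rangle|\le C\sigma^2e^{3\delta/h}.\tag{7.4}$$

*Step 3: the volume of a class.* Let $(v_i)_{i\le\nu}$ be a basis of $\mathcal V$, orthonormal in $L^2(B)$. Let $T$ be the matrix with entries $T_{i\alpha}=\langle e_\alpha u,v_i\rangle$, and denote its columns by $T_\alpha$. By Proposition 5.1, every unit vector $y\in\mathbb C^\nu$ satisfies $\max_\alpha|y\cdot T_\alpha|\ge e^{-C_1\delta/h}$. In particular $T$ has rank $\nu$.

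Choose $\nu$ columns forming a matrix $T_0$ with $|\det T_0|$ maximal. By Cramer's rule, every column of $T$ is a combination of these, with coefficients of modulus at most 1. Hence $\|T_0^{-1}\|\le\nu^{1/2}e^{C_1\delta/h}$.

By (7.4), all the $t'$ of the class lie in the set $\{|T(t'-t)|\le C\sigma^2e^{3\delta/h}\}$. The sections of this set along the $\nu$ chosen coordinates have diameter at most
$$C\nu^{1/2}\sigma^2e^{(C_1+3)\delta/h}\le\sigma e^{-\delta/h}.$$
Its relative volume in the cube is therefore at most $e^{-\nu\delta/h}$.

Summing over the classes and the cells, we bound the probability by
$$\max_h\ \exp\big(O(1/h)+(C_2\mu-c\delta)h^{-n}\big).$$
Since $C_2\mu=c\delta/2$ and $n\ge2$, this is the required estimate. ∎

## 8. Reductio ad absurdum

We apply Proposition 7.1 to a countable family of data. All intervals, balls and numbers are rational, and $\phi$ is a rational affine function on a rational ball and a rational constant elsewhere. Fix $t$ outside the union of the corresponding null sets and of the null set of Lemma 4.1.

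Suppose that (3.1) fails along a sequence $(h,z)\to(0,E)$, with $\|u\|=1$. After extracting a subsequence, the limits
$$F=\lim\big(-h\ln\|(P-z)u\|\big),\qquad\Phi_B=\lim\big(-h\ln\|u\|_B\big)\in[0,\infty]$$
exist for all rational balls $B$. We have $F\ge\varepsilon$, and $F<\infty$ by (4.3).

The function $\Phi(x)=\sup_{B\ni x}\Phi_B$ is lower semicontinuous. From its definition and compactness,
$$\|u\|_O\ge e^{-(\Phi(x)+o(1))/h}\quad\text{if $O$ is open and }x\in O,\tag{8.1}$$
$$\|e^{\phi/h}u\|_{K'}=O(e^{-c/h})\quad\text{if $\phi$ is continuous and $\phi<\Phi$ on the compact set $K'$,}\tag{8.2}$$
with some $c>0$.

**Lemma 8.1.** *Let $x_0\in\Omega$ satisfy $\Phi(x_0)<F$, and suppose that, near $x_0$,*
$$\Phi(x)\ge\Phi(x_0)+\zeta\cdot(x-x_0)-C|x-x_0|^2 .$$
*Then $|\zeta|\le\kappa(x_0)$.*

*Proof.* Suppose not. Enlarge $X$ to a rational ball containing $x_0$, and take $l$ and $b_0$ from Proposition 6.1. We choose the data of Section 7 in the following order.

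- Take rational $L>F$ and $a>0$, with $2a<F-\Phi(x_0)$.
- Take $s$ so small that Proposition 6.1 applies, that $Cs\le a$, and that $\Phi>\Phi(x_0)+l-b_0s/4$ on $\overline{B(x_0,3s)}$.
- Take a rational ball between $B(x_0,2s)$ and $B(x_0,3s)$. On this ball let $\phi$ be rational affine, with $l-b_0s/2\le\phi\le l-b_0s/4$. Put $\phi=-L-1$ elsewhere.
- Take a rational $\delta\le1$ with $b=2(C_1+5)\delta\le\min(a,b_0s/2)$.
- Take a rational ball $B\ni x_0$ whose radius is small compared with $\delta$ and $s$, and then a rational $c$ as in Proposition 6.1.

Along the sequence, condition 1 of Section 7 eventually holds by Lemma 4.2. Condition 3 holds by Proposition 6.1, since $\phi_+\ge l_+-b_0s/2$ on $B(x_0,2s)$.

Finally, $\|u\|_B\ge e^{-(\Phi(x_0)+o(1))/h}$ by (8.1), and $\Phi\ge\Phi(x_0)-Cr$ on $\overline{9B}$. So (8.2) shows that $u/\|u\|_B$ satisfies condition 2. This contradicts Proposition 7.1. ∎

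*Proof of Theorem 3.1.* Put $\Psi=\min(\Phi,F)$. We claim that
$$\Psi(y)\le\Psi(x)+d^\Omega_E(x,y),\qquad x,y\in\Omega.\tag{8.3}$$
This is the subgradient criterion for Lipschitz functions (compare [CSW]), whose proof is short.

Let $B(y,2\varrho)\Subset\Omega$ and $\Lambda>\sup_{B(y,2\varrho)}\kappa$. Choose a smooth function $g$ on $[0,2\varrho)$ with $g(\tau)=\Lambda\tau$ for $\tau\le\varrho$, $g'\ge\Lambda$, and $g\to\infty$ at $2\varrho$. The function $\Psi(x)+g(|x-y|)$ attains its minimum at some $x_0$.

If $x_0\ne y$, then $\Psi(x_0)<\Psi(y)\le F$, so $\Phi(x_0)=\Psi(x_0)$. Since $\Phi\ge\Psi$, the hypothesis of Lemma 8.1 then holds with $|\zeta|\ge\Lambda>\kappa(x_0)$, which is impossible. Hence $x_0=y$, and $\Psi(y)\le\Psi(x)+\Lambda|x-y|$ for $|x-y|\le\varrho$. Subdividing paths gives (8.3).

Let $\beta=\inf_Y\Psi$. By (8.3), $\Phi\ge\beta-D$ on $K$. Thus (8.2) and (8.1) give
$$\|u\|_K\le e^{-(\beta-D-o(1))/h},\qquad\|u\|_Y+\|(P-z)u\|\ge e^{-(\beta+o(1))/h}.$$
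So (3.1) holds along the subsequence, a contradiction. ∎

*Proof of Corollary 3.2.* The upper bound is the Agmon estimate. That estimate also shows that cutting off $u_h$ outside a large enough ball produces an error $O(e^{-(d_E(\mathcal A_E,Y)+1)/h})$ in the equation. Apply Theorem 3.1 to the cut-off function, with $K$ a small compact neighborhood of $\mathcal A_E$. We have $\|u_h\|_K\to1$, and $\mathcal A_E$ has Agmon diameter zero. ∎

## 9. Proof of Theorems 3.3 and 3.4

We fix $t$ such that Theorem 3.1 holds, and write $\mathcal M=\mathcal M_E$, $S=S(E)$ and $\Sigma=\{R\le|x|\le R+1\}$. Throughout, $(h,z)$ is close to $(0,E)$.

### 9.1. Compactly supported functions

**Proposition 9.1.** *For every ball $X$, every $\varepsilon>0$ and all $u\in H^2_0(X)$,*
$$\|u\|_\Sigma\le e^{\varepsilon/h}\|(P-z)u\|,\qquad\|u\|\le e^{(S+\varepsilon)/h}\|(P-z)u\| .$$

*Proof.* By continuity, (2.3) holds on $\{|x|\ge R-3s\}$ for some $s>0$. On the part of this region inside $\overline X$, the weight $\psi=\epsilon|x|^2/2$ satisfies (4.1) for all small $\epsilon>0$. Indeed, the condition is empty for $j<N$, and for $j=N$ the quantity in (4.1) equals
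$$\epsilon\big(2(E-V_N)-x\cdot\nabla V_N\big)+4\epsilon^3|x|^2 .$$
Applying (4.2) with a cut-off that varies inside $K=\{R-3s\le|x|\le R-2s\}$, we obtain
$$\|u\|_{\{|x|>R-s\}}\le e^{C\epsilon/h}\|(P-z)u\|+e^{-c\epsilon/h}\|u\|_K .$$
Theorem 3.1, with $Y=\{R-s<|x|<R\}$ and $D=0$, allows us to absorb the last term. Thus $\|u\|_{\{|x|>R-s\}}\le e^{\varepsilon/h}\|(P-z)u\|$ for every $\varepsilon>0$, which contains the first assertion.

By ellipticity, $\|u\|\le C(\|u\|_{K'}+\|(P-z)u\|)$ for any compact neighborhood $K'$ of $\mathcal A_E\cap\overline X$. Moreover $d_E^\Omega(x,Y)=d_E(x,\mathcal M)$ for $x\in\Omega$. The second assertion follows from Theorem 3.1, applied to $K'\cap\{|x|\le R-s\}$ and $Y$. ∎

### 9.2. Outgoing solutions

Fix a small $\theta\in(0,1/7)$, and then a large $R'>R+2$. Let $g_1$ and $g_2$ be smooth non-decreasing functions, passing from 0 to 1 on $[R',2R']$ and on $[6R',7R']$ respectively. Let $P_{(k)}$ be the restriction of $P$ to the contour
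$$x\mapsto(1+i\theta g_k(|x|))x,\qquad k=1,2 .$$
Near $E$, the resonances are the eigenvalues of $P_{(1)}$, and the continued cut-off resolvent is $\chi(P_{(1)}-\rho)^{-1}\chi$ when $\operatorname{supp}\chi\subset B(0,R'-1)$.

Let $|\operatorname{Im}\rho|\le h$ and $z=\operatorname{Re}\rho$. Let $f\in L^2$ be supported in $B(0,R'-1)$, and let $u_{(1)}\in H^2$ solve $(P_{(1)}-\rho)u_{(1)}=f$. Solutions of an equation with holomorphic coefficients continue holomorphically along a compactly supported deformation of contours on which the equation stays elliptic [SjZw, Lemma 3.1]. This applies here, the principal part being the scalar Laplacian. So $u_{(1)}$ continues to a solution $u_{(2)}\in H^2$ on the second contour. We write $u=u_{(2)}$, so that $(P-\rho)u=f$ in $B(0,6R')$.

We recall the usual non-trapping estimate, in the form needed here.

**Lemma 9.2.** *Let $Z$ be a closed set on which $V_j>E$ for $j<N$. Suppose that no half-trajectory of $p_N$ of energy $E$ stays over a bounded part of $Z$. Then $\|w\|\le Ch^{-1}\|(P_{(k)}-\rho)w\|$ for $w\in H^2$ supported in $Z$.*

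*Proof.* Otherwise there is a sequence with $\|w\|=1$ and $(P_{(k)}-\rho)w=o(h)$. The components $w_j$ with $j<N$ are $O(h)$ in $H^2_h$, by ellipticity. So $w_N$ solves the distorted scalar equation up to $o(h)$.

Since $x\cdot\nabla V_N\to0$ at infinity in a complex sector, the imaginary part of the distorted symbol is at most $-c\theta g_k$ near the set where its real part equals $E$. The equation is therefore elliptic where $g_k>0$, uniformly at infinity, and it has the sign needed to propagate estimates forward along the flow [DyZw, Section E.4]. Every backward trajectory leaves $Z$ or enters $\{g_k>0\}$. Hence $w_N\to0$, a contradiction. ∎

Set
$$\mathcal N=\|u\|_{B(0,6R')},\qquad M=\|u\|_\Sigma+h^{-1}\|f\|,\qquad Q^2=|\operatorname{Im}\rho|\,\mathcal N^2+\|f\|\,\mathcal N+\|f\|^2 .$$
We have
$$\|u_{(k)}\|_{\{|x|\ge R\}}\le CM,\qquad\|u_{(1)}\|_{\{2R'\le|x|\le7R'\}}\le Ce^{-c/h}M.\tag{9.1}$$
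The first bound is Lemma 9.2 with $Z=\{|x|\ge R\}$ and a cut-off varying inside $\Sigma$. The second follows from the first, because the ellipticity on $\{g_1>0\}$ survives conjugation by a small exponential weight compactly supported there.

Let $\tilde u(r)=r^{(n-1)/2}u(r\,\cdot)\in L^2(S^{n-1})$. Let $\chi_0\in C_0^\infty((R',6R');[0,1])$ equal 1 on $[3R',5R']$, and put
$$G(r)=e^{-\beta(r-4R')^2/h},\qquad y=\chi_0G\tilde u .$$

**Lemma 9.3.** *If $\beta>0$ is small enough, there is $c>0$ such that $\|y\|\le Ch^{-1/2}Q+Ce^{-c/h}M$.*

*Proof.* We first show that $y$ has essentially only positive frequencies. Let $\xi\le\beta R'$. By Cauchy's theorem, the integral of $e^{-ir\xi/h}G\tilde u$ over $[R',6R']$ equals its integral along the first contour over $[R',7R']$, minus its integral along the second contour over $[6R',7R']$.

On these curves $0\le\operatorname{Im}r\le R'$. So $|e^{-ir\xi/h}G|\le e^{-2\beta R'^2/h}$ where $|\operatorname{Re}r-4R'|\ge2R'$, and $|e^{-ir\xi/h}G|\le e^{2\beta R'^2/h}$ everywhere. By (9.1), the integral is $O(e^{-c/h}M)$ if $\beta$ is small. Inserting $\chi_0$ changes it by an error of the same type.

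Thus the semiclassical Fourier transform of $y$ is $O(e^{-c/h}M)$, uniformly for $\xi\le\beta R'$. We use this for $\xi\ge-e^{c/(2h)}$, and the bound $\|y\|_{H^2_h}\le CM$ for the remaining negative frequencies. With a new $c>0$, we obtain
$$\langle hD_ry,y\rangle\ge\beta R'\|y\|^2-Ce^{-2c/h}M^2 .$$

On the other hand, let $\Theta(x)=\int_{|x|}^\infty(\chi_0G)^2dr$. Computing $\frac ih\langle[P,\Theta]u,u\rangle$ directly and by means of the equation gives the flux identity
$$\langle hD_ry,y\rangle+O(h)\|y\|^2=-h^{-1}\big(\operatorname{Im}\rho\,\langle\Theta u,u\rangle+\operatorname{Im}\langle\Theta f,u\rangle\big).\tag{9.2}$$
The right-hand side is $O(h^{-1}Q^2)$, and the lemma follows. ∎

### 9.3. Completion of the proofs

*Proof of Theorem 3.3.* Let $\varepsilon>0$ be small compared with the constant $c$ of Lemma 9.3. Let $\chi_\varepsilon\in C_0^\infty$ be a radial cut-off that passes from 1 to 0 inside the shell $\{\beta(|x|-4R')^2<\varepsilon\}$. By Lemma 9.3 and interior estimates,
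$$\|(P-z)\chi_\varepsilon u\|\le e^{2\varepsilon/h}(Q+e^{-c/h}M).$$
The first part of Proposition 9.1 gives $M\le e^{4\varepsilon/h}(Q+e^{-c/h}M)$, and hence $M\le2e^{4\varepsilon/h}Q$. The second part and (9.1) then give $\mathcal N\le e^{(S+5\varepsilon)/h}Q$, that is,
$$\mathcal N^2\le e^{(2S+10\varepsilon)/h}\big(|\operatorname{Im}\rho|\,\mathcal N^2+\|f\|\,\mathcal N+\|f\|^2\big).$$
If $|\operatorname{Im}\rho|\le e^{-(2S+11\varepsilon)/h}$, we conclude that $\mathcal N\le e^{(2S+11\varepsilon)/h}\|f\|$. For $f=0$, this and (9.1) give $u_{(1)}=0$, so $\rho$ is not a resonance. For general $f$ it is the resolvent bound, since $\varepsilon$ is arbitrary. ∎

*Proof of Theorem 3.4.* Here $S=S_0$, so Theorem 3.3 gives the lower bound on the width. The upper bound is classical, and we recall why it holds in our setting.

Take $f=0$ and $\mathcal N=1$. Put $d=d_E(\cdot,\mathcal M)$ and $K=\{2\varepsilon\le d\le3\varepsilon\}$. Lemma 9.2, with $Z=\{d\le3\varepsilon\}$, gives $\|u\|_{\{d\le2\varepsilon\}}\le C\|u\|_K$. The Agmon estimate in the forbidden region $\{\varepsilon/2\le d\le S_0-\varepsilon/2\}$ gives
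$$\|u\|_K\le Ce^{-(S_0-5\varepsilon)/h}+Ce^{-\varepsilon/(2h)}\|u\|_{\{d\le\varepsilon\}} .$$
Hence $M=O(e^{-(S_0-5\varepsilon)/h})$. In (9.2), the left-hand side is $O(M^2)$, while $\langle\Theta u,u\rangle\ge c\sqrt h$. So $|\operatorname{Im}\rho|=O(e^{-(2S_0-10\varepsilon)/h})$. ∎

## 10. About examples

Let $P^0$ satisfy Assumptions 1 and 2 of [MaSo]. The regularity and connectedness of the well, its separation from $\{V_2\le E\}$, and the non-trapping property are stable under small compactly supported perturbations. So, for $\Omega$ a large ball and $\eta$ small, Theorem 3.4 applies at all energies near 0. The same holds for the shape resonances of [DaMa].

The unperturbed operator may be exceptional. If its interaction vanishes, the well produces real eigenvalues. Less trivial exceptions, with separated variables, are described in [MaSo, Section 10]. By Theorem 3.4, almost every arbitrarily small smooth perturbation destroys these abnormally long life-times.

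Similarly, Datchev and Jin [DaJi] exhibit radial potentials with $\max V<E$ whose cut-off resolvent is exponentially large, and they suggest that radial symmetry cannot simply be dropped. In this case $S(E)=0$, and Theorem 3.3 confirms their expectation: after almost every small perturbation, the bound is $e^{o(1)/h}$. It cannot be replaced by a power of $h$ when compactly supported $O(h^\infty)$ quasimodes persist.

Finally, the proof gives no rate of convergence in (1.1), and it makes essential use of perturbations that are not analytic. For a prescribed analytic potential, the criteria of [DaMa, MaSo] remain the relevant ones.

## References

[As] S. Ashida, *Molecular predissociation resonances below an energy level crossing*, arXiv:1707.07963.

[Bu] N. Burq, *Lower bounds for shape resonances widths of long range Schrödinger operators*, Amer. J. Math. 124 (2002).

[CSW] F. H. Clarke, R. J. Stern, P. R. Wolenski, *Subgradient criteria for monotonicity, the Lipschitz condition, and convexity*, Canad. J. Math. 45 (1993).

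[DaJi] K. Datchev, L. Jin, *Exponential lower resolvent bounds far away from trapped sets*, arXiv:1705.03976.

[DaMa] M. Dalla Venezia, A. Martinez, *Widths of highly excited shape resonances*, arXiv:1603.06791.

[DiSj] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

[DuGu] J. J. Duistermaat, V. Guillemin, *The spectrum of positive elliptic operators and periodic bicharacteristics*, Invent. Math. 29 (1975).

[DyZw] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[FLM] S. Fujiié, A. Lahmar-Benbernou, A. Martinez, *Width of shape resonances for non globally analytic potentials*, J. Math. Soc. Japan 63 (2011).

[GrMa] A. Grigis, A. Martinez, *Resonance widths for the molecular predissociation*, Anal. PDE 7 (2014).

[HeSj] B. Helffer, J. Sjöstrand, *Résonances en limite semi-classique*, Mém. Soc. Math. France 24–25 (1986).

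[Hö] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[Kl] M. Klein, *On the mathematical theory of predissociation*, Ann. Physics 178 (1987).

[Lo] A. Logunov, *Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure*, Ann. of Math. 187 (2018).

[LoMa] A. Logunov, E. Malinnikova, *Quantitative propagation of smallness for solutions of elliptic equations*, Proc. ICM 2018.

[Ma] A. Martinez, *Estimations de l'effet tunnel pour le double puits II. États hautement excités*, Bull. Soc. Math. France 116 (1988).

[MaSo] A. Martinez, V. Sordoni, *Widths of highly excited resonances in multidimensional molecular predissociation*, arXiv:1806.07142.

[RuVe] M. Rudelson, R. Vershynin, *No-gaps delocalization for general random matrices*, Geom. Funct. Anal. 26 (2016).

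[Sj] J. Sjöstrand, *Weyl law for semi-classical resonances with randomly perturbed potentials*, arXiv:1111.3549.

[SjZw] J. Sjöstrand, M. Zworski, *Complex scaling and the distribution of scattering poles*, J. Amer. Math. Soc. 4 (1991).

[ToWu] J. A. Toth, X. Wu, *Reverse Agmon estimates in forbidden regions*, arXiv:1804.06380.

[Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
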